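\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm*}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\pt}{\mathbin{\hat{\otimes}}}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\Prob}{\mathrm{Prob}}

\begin{document}
\title[Relative assembly and $\ell^1$-algebras]{Relative assembly and $\ell^1$-algebras:\\ the relative Novikov conjecture for coarsely embeddable groups}
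\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the relative Novikov conjecture and the $\ell^1$-strong relative Novikov property for every homomorphism $\Gamma_1\to\Gamma_2$ such that $\Gamma_1$ is an extension of coarsely embeddable groups and the maximal assembly map of $\Gamma_2$ is rationally injective. To do so, we establish the Bost conjecture with coefficients for such groups $\Gamma_1$, together with an analogue for signatures. We also show that the maximal strong relative Novikov conjecture is false, already for torsion-free hyperbolic groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi:\Gamma_1\to\Gamma_2$ be a homomorphism of countable groups. If $W$ is a compact oriented smooth manifold whose boundary inclusion is mapped to $B\phi:B\Gamma_1\to B\Gamma_2$, then $L(W)\cap[W,\partial W]$ pushes forward to a class in $H_*(B\phi;\Q)$. The \emph{relative Novikov conjecture} for $\phi$ says that this class is invariant under orientation preserving homotopy equivalences of pairs. It follows from rational injectivity of the relative assembly map of \cite{CWY,DG1} for the maximal group $C^*$-algebras.

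Deeley and Goffeng \cite[Theorem 3]{DG2} proved rational injectivity of relative assembly in two situations. For the reduced completions, they treated homomorphisms of hyperbolic groups with amenable kernel. For the $\ell^1$-completions, they treated polynomially bounded homomorphisms of groups with polynomially bounded cohomology. Deng, Tian, Xie and Yu \cite{DTXY} later obtained the relative Novikov conjecture when $\Gamma_2$ embeds coarsely in Hilbert space and $\ker\phi$ is a-T-menable or hyperbolic; see also Kubota \cite{Ku}. They conjectured that the maximal relative assembly map is always injective.

Tian, Xie and Yu \cite{TXY} prove injectivity, for all pairs of coarsely embeddable groups, of an assembly map into a different algebra built from the $\gamma$-element. One arXiv version of that paper announces the relative Novikov conjecture for such pairs as an application, while another does not list it among its results. We do not use their results.

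\subsection{Main results}
Write $\mu_\Gamma:K^{\rm top}_*(\Gamma)\to K_*(C^*\Gamma)$ for the maximal Baum--Connes assembly map. We call $\Gamma$ an \emph{extension of coarsely embeddable groups} if it has a normal subgroup $\Lambda$ such that $\Lambda$ and $\Gamma/\Lambda$ embed coarsely in Hilbert space. Examples include all exact groups, and hence all linear groups and all subgroups of hyperbolic groups.

\begin{thm*}[See Corollary \ref{maincor}]\label{A}
Let $\phi:\Gamma_1\to\Gamma_2$ be any homomorphism. Assume that $\Gamma_1$ is an extension of coarsely embeddable groups and that $\mu_{\Gamma_2}$ is rationally injective. Then the relative Novikov conjecture holds for $\phi$, and $\phi$ has the $\ell^1$-strong relative Novikov property.
\end{thm*}

The theorem applies whenever $\ker\phi$ and $\Gamma_2$ are coarsely embeddable. It therefore contains the topological statements of \cite{DTXY} and \cite{TXY} quoted above, and it requires no geometric hypothesis on $\Gamma_2$.

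Weinberger \cite{We} observed that the relative conjecture follows from an injectivity statement for $\Gamma_2$ and an isomorphism statement for $\Gamma_1$. The map $\mu_{\Gamma_1}$ is not surjective in general, and the next result replaces its surjectivity. For an invertible self-adjoint matrix $h$ over a $C^*$-algebra, let $\sigma(h)=[p_+]-[p_-]$ be the difference of its positive and negative spectral projections.

\begin{thm*}[See Theorem \ref{bost} and Corollary \ref{ext}]\label{B}
Let $\Gamma$ be an extension of coarsely embeddable groups.
\begin{enumerate}
\item The Bost assembly map $K^{\rm top}_*(\Gamma;B)\to K_*(\ell^1(\Gamma;B))$ is an isomorphism for every separable $\Gamma$-$C^*$-algebra $B$.
\item If $h=h^*$ is invertible in $M_k(\ell^1(\Gamma))$, then $\sigma(h)\in K_0(C^*\Gamma)\otimes\Q$ lies in the image of $\mu_\Gamma\otimes\Q$.
\end{enumerate}
\end{thm*}

The Bost conjecture was known for a-T-menable and hyperbolic groups and for groups acting properly on suitable nonpositively curved spaces \cite{La}, and it passes to colimits \cite{BEL}. To our knowledge it was open for general exact groups. One of its consequences, the $\ell^1$-Bass conjecture, has recently been proved for all groups \cite{OAI}.

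Theorem \ref{A} cannot be obtained from injectivity of relative assembly for group $C^*$-algebras.

\begin{thm*}[See Theorem \ref{counter}]\label{C}
There is a surjection $\phi$ of torsion-free hyperbolic groups whose relative assembly map has a kernel element of infinite order, for every choice of $C^*$-completions to which $\phi$ extends. In particular, the maximal strong relative Novikov conjecture of \cite{DTXY} is false.
\end{thm*}

We do not prove the relative Novikov conjecture for all homomorphisms, a statement which contains the Novikov conjecture. Our main tool, Theorem \ref{transfer}, holds for every countable group, but we can draw Theorem \ref{B} from it only with the help of a coarse embedding. The groups with polynomially bounded cohomology in \cite{DG2} are covered only when they satisfy the hypotheses of Theorem \ref{A}.

\subsection{Context in the Dirac--dual Dirac method}
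A coarsely embeddable group acts on a compact convex set $X$ in such a way that the Baum--Connes conjecture holds with coefficients in $C(X)$ \cite{Hi,STY,Tu}. This gives injectivity of assembly. Surjectivity requires a transfer back from $X$ to a point, in the spirit of the work of Farrell and Jones. We build one from the de Rham complex of $X$, allowing slowly growing Banach representations as Lafforgue does \cite{La}.

The difficulty is that $X$ has infinite dimension. We use a norm on $n$-forms, modelled on Hadamard's determinant inequality, in which $df\wedge$ has norm $O(\sqrt n)$ while the radial homotopy has norm $O(1/n)$. The closed $n$-forms are then almost a module over $C(X)$, so the complex can be cut off in degree $n$. Lower degrees are handled by a renorming of Rota--Strang type \cite{RS}. To treat signatures we tensor each representation with its conjugate dual. This is an analytic version of the multiplicative hyperbolic form of Bartels and L\"uck \cite{BL}.

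\subsection{Notation}
Groups are countable and carry a proper symmetric length function $\ell$. The projective tensor product is denoted by $\pt$. For a Banach algebra $D$, we write $D^+$ for its unitization and $D^\flat$ for its conjugate opposite algebra, so that $a\mapsto a^\flat$ is conjugate linear and reverses products. An operator between Banach spaces is \emph{approximable} if it is a norm limit of finite rank operators, and $\K$ denotes the approximable operators.

A \emph{coefficient algebra} for $\Gamma$ is a Banach $*$-algebra $\B$ with isometric involution and isometric $\Gamma$-action, in which products span a dense subspace. We write $\ell^1_s(\Gamma;\B)$ for the crossed product with norm $\sum_g\|b_g\|\exp(s\ell(g))$, and omit $s$ when $s=0$.

\section{Preliminaries}

\subsection{Signatures over Banach $*$-algebras}
We need a variant of Karoubi's hermitian $K$-theory \cite{Ka}, and include the proofs.

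\begin{define}
A \emph{form} over a Banach $*$-algebra $\A$ is an invertible self-adjoint matrix over $\A^+$ whose scalar part has signature zero. Let $W(\A)$ be the set of forms modulo homotopy and block sum with scalar forms. Put
\[\WW(\A):=(W(\A)\otimes\Q)/\langle[h]+[-h]\rangle.\]
\end{define}

Block sum makes $W(\A)$ an abelian group. Indeed, $h\oplus(-h)$ is congruent by a scalar matrix to $\left(\begin{smallmatrix}0&h\\h^*&0\end{smallmatrix}\right)$, and $h\oplus h^{-1}$ is connected to $1$ through invertibles. The group $\WW(\A)$ is a natural direct summand of $W(\A)\otimes\Q$. For a $C^*$-algebra $A$, the signature defines a natural map $\sigma:\WW(A)\to K_0(A)\otimes\Q$.

\begin{lemma}\label{W}
The functors $W$ and $\WW$ are homotopy invariant and half exact, and they commute with closures of increasing unions of closed $*$-subalgebras. If $\A=\CC\times\CC^\flat$ with the involution exchanging the factors, then $W(\A)\cong K_1(\CC)$ and $\WW(\A)=0$.
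\end{lemma}

\begin{proof}
Homotopy invariance is clear, and continuity holds because invertibility is an open condition. If a form $h'$ is close to $h$, then $h'=v^*hv$ with $v=(h^{-1}h')^{1/2}$. Hence homotopic forms are congruent by a product of exponentials. Such products lift along surjections, which gives half exactness.

A form over $\CC\times\CC^\flat$ is $J+u+u^*$, where $J$ is scalar, $u$ is a matrix over $\CC$, and $J+u$ is invertible. Sending it to $[1+J^{-1}u]$ identifies $W(\A)$ with $K_1(\CC)$. The forms $h$ and $-h$ have the same image, so $\WW(\A)=0$.
\end{proof}

The usual mapping cone argument \cite[\S21.4]{Bl} now gives long exact sequences extending to the left by suspensions. In particular, both functors are split exact.

\begin{lemma}\label{morita}
Let $e$ be a self-adjoint idempotent multiplier of $\A$. Assume that $\A e\A$ spans a dense subspace of $\A$ and that products span a dense subspace of $e\A e$. Then $W(e\A e)\to W(\A)$ is an isomorphism. The same holds for $\WW$ and, without involutions, for $K_1$.
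\end{lemma}

\begin{proof}
After a small perturbation, any form can be written $h=J+\xi m\xi^*$. Here $J$ is scalar, $\xi$ is a rectangular matrix over $\A e$, and $m$ is a block sum of copies of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Elementary congruences take
$\left(\begin{smallmatrix}J&\xi\\ \xi^*&-m\end{smallmatrix}\right)$
both to $h\oplus(-m)$ and to $J\oplus(-m-\xi^*J^{-1}\xi)$. The last summand is a form over $e\A e$, which proves surjectivity.

Apply this to $\A'=\{f\in C([0,1],\A): f(0)\in e\A e,\ f(1)=0\}$, in which $\A'e\A'$ spans a dense subspace. Since $e\A'e$ is contractible, $W(\A')=0$. Every class in the kernel of $W(e\A e)\to W(\A)$ comes from $W(\A')$, so the map is injective. For $K_1$, use $\A\times\A^\flat$.
\end{proof}

\subsection{Equivariant Kasparov theory}
A separable $\Gamma$-$C^*$-algebra is \emph{weakly contractible} if it is zero in $KK^G$ for every finite subgroup $G$. Let $\CI$ be the localizing subcategory of $KK^\Gamma$ generated by the algebras induced from finite subgroups. We use the following results.

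\begin{enumerate}
\item[(K1)] A homotopy invariant, split exact functor on separable $\Gamma$-$C^*$-algebras descends to $KK^\Gamma$ if it inverts the inclusions $B\otimes\K(\mathcal H_1)\to B\otimes\K(\mathcal H_1\oplus\mathcal H_2)$, for separable unitary representations $\mathcal H_1\ne0$ and $\mathcal H_2$. Natural transformations descend as well \cite{Me}.
\item[(K2)] There is an exact triangle $P\to\C\to P'$ with $P\in\CI$ and $P'$ weakly contractible. The map $K_*(P\rtimes\Gamma)\to K_*(C^*\Gamma)$ is identified with $\mu_\Gamma$. The functor $K^{\rm top}_*(\Gamma;\cdot)$ is homological, preserves direct sums and vanishes on weakly contractible algebras. Proper algebras belong to $\CI$ \cite[\S\S4, 5, 7]{MN}.
\item[(K3)] If $Q$ is coarsely embeddable, there is a totally disconnected compact metrizable $Q$-space $Y$ such that $C(\Prob(Y))\in\CI\subseteq KK^Q$.
\end{enumerate}

To obtain (K3), take a compact metrizable $Y$ such that $Y\rtimes Q$ has a proper continuous function of conditionally negative type \cite[\S\S5, 6]{STY}. Such a function pulls back to a totally disconnected extension of $Y$, and it integrates to one on $\Prob(Y)\rtimes Q$. By Tu's theorem \cite{Tu}, $C(\Prob(Y))$ is then a retract in $KK^Q$ of a proper algebra.

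\subsection{Relative assembly and relative higher signatures}
Let $\A_i$ be Banach $*$-algebra completions of $\C[\Gamma_i]$ to which $\phi$ extends. By \cite[\S2]{DG2}, relative assembly fits into a commuting diagram with exact rows
\begin{equation}\label{ladder}
\begin{CD}
K_*(B\Gamma_1)@>>>K_*(B\Gamma_2)@>>>K_*(B\phi)@>>>K_{*-1}(B\Gamma_1)\\
@VVV @VVV @VV\mu^{\phi}V @VVV\\
K_*(\A_1)@>>>K_*(\A_2)@>>>K_*^{\rm geo}(pt;\phi_\A)@>>>K_{*-1}(\A_1).
\end{CD}
\end{equation}
The \emph{$\ell^1$-strong relative Novikov property} is rational injectivity of $\mu^\phi$ for $\A_i=\ell^1(\Gamma_i)$.

The map $\mu_\Gamma$ is natural for all group homomorphisms \cite{Va}, as is the map $\iota:K_*(B\Gamma)\to K_*^{\rm top}(\Gamma)$. Moreover, $\iota\otimes\Q$ has a natural left inverse $\varrho$. It is given by $K^{\rm top}_*(\Gamma)\to K_*(\underline E\Gamma/\Gamma)$ and the rational homology equivalence $B\Gamma\to\underline E\Gamma/\Gamma$; compare \cite[\S7]{BCH}.

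We also use two standard facts about symmetric $L$-theory.

\begin{enumerate}
\item[(L1)] The assembly maps $A:H_n(B\Gamma;\LL^\bullet)\to L^n(\Z\Gamma)$ and $A:H_n(B\phi;\LL^\bullet)\to L^n(\Z\phi)$ fit into a diagram like \eqref{ladder}. Rationally, $H_n(\,\cdot\,;\LL^\bullet)=\bigoplus_{k\ge0}H_{n-4k}(\,\cdot\,;\Q)$. The image of $L(W)\cap[W,\partial W]$ assembles to the relative symmetric signature, which is a homotopy invariant \cite{Ra}.
\item[(L2)] For $n\equiv0\bmod4$, an element of $L^n(\Z\Gamma)$ gives the Witt class of an invertible self-adjoint matrix over $\C[\Gamma]$, and hence a signature in $K_0(C^*\Gamma)$. Rationally, $\sigma A(y)=\mu_\Gamma\iota(y')$, where $\mathrm{ch}(y')$ is obtained from $y$ by multiplying its component in $H_{2j}$ by $2^j$. This is the Mishchenko--Kasparov index theorem for the signature operator \cite{Kas,HR}. In particular, rational injectivity of $\mu_\Gamma$ implies that of $A$, in all degrees by taking products with tori.
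\end{enumerate}

\section{Fredholm complexes and signatures}

We treat two cases at the same time.
\begin{itemize}
\item In the \emph{hermitian case}, $T=\WW$ and $\N(D)=D\pt D^\flat$, with involution $(a\otimes b^\flat)^*=b\otimes a^\flat$. No involution on $D$ is needed.
\item In the \emph{linear case}, $T=K_1$ and $\N(D)=D$. Involutions are ignored, and ``form'' means an invertible matrix with scalar part $1$.
\end{itemize}
Fix a coefficient algebra $\B$. For a Banach algebra $D$ with an isometric $\Gamma$-action, trivial unless specified, put
\[\Phi(D):=T\big(\ell^1(\Gamma;\B\pt\N(D))\big).\]
Thus $\Phi(\C)=T(\ell^1(\Gamma;\B))$.

\subsection{Exactness}

\begin{lemma}\label{Phi}
The functor $\Phi$ is homotopy invariant and split exact. It is half exact on extensions that have a bounded linear section. If $e$ is an invariant idempotent multiplier of $D$, with $DeD$ dense in $D$ and products dense in $eDe$, then $\Phi(eDe)\cong\Phi(D)$.
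\end{lemma}

\begin{proof}
We give the hermitian case, the linear case being simpler. Homotopy invariance is clear. The last claim is Lemma \ref{morita} for the multiplier $e\otimes e^\flat$.

Let $0\to I\to D\to D'\to0$ have a bounded linear section. The kernel of $\N(D)\to\N(D')$ contains $\N(I)$ as a closed ideal. The quotient is the algebra
\[(I\pt D'^\flat)\times(D'\pt I^\flat),\]
whose factors are exchanged by the involution. All of this persists after applying $\ell^1(\Gamma;\B\pt\,\cdot\,)$. By Lemma \ref{W}, $\WW$ vanishes on the resulting quotient and on its suspension. So $\Phi(I)$ is $\WW$ of the kernel of $\ell^1(\Gamma;\B\pt\N(D))\to\ell^1(\Gamma;\B\pt\N(D'))$. Both exactness claims follow.
\end{proof}

\begin{cor}\label{KK}
For a homomorphism $p:\Gamma\to Q$, the functor $C\mapsto\Phi(p^*C)$ descends to a homological functor on $KK^Q$ that preserves countable direct sums. For a coefficient algebra $\CC$, the same holds on $KK^\Gamma$ for $B\mapsto T(\ell^1(\Gamma;B\pt\CC))$.
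\end{cor}

\begin{proof}
The hypotheses of (K1) hold by Lemmas \ref{Phi}, \ref{W} and \ref{morita}. Mapping cylinder extensions have bounded linear sections, so the functors are homological. Direct sums are preserved by split exactness and continuity.
\end{proof}

\subsection{The index of a split resolution}
Let $\rho:\C[\Gamma]\to D$ be a homomorphism, not necessarily unital, with $\|\rho(g)\|\le\mathrm{const}\cdot\exp(s\ell(g))$. Put $u_\rho(g)=\rho(g)\otimes\rho(g^{-1})^\flat$ in the hermitian case and $u_\rho=\rho$ in the linear case. Then $u_\rho$ is multiplicative, and $u_\rho(g)^*=u_\rho(g^{-1})$ in the hermitian case. We obtain a bounded $*$-homomorphism, natural in $D$,
\[\rho^\sharp:\ell^1_{2s}(\Gamma;\B)\to\ell^1(\Gamma;\B\pt\N(D)),\qquad bg\mapsto(b\otimes u_\rho(g))g.\]

\begin{define}
A \emph{split resolution} is a finite complex $E=(E^0\xrightarrow{d}\cdots\xrightarrow{d}E^n)$ of Banach spaces and bounded maps, with an inclusion $\C\subseteq\ker d|_{E^0}$, such that the augmented complex has a bounded contraction. Let $D(E)$ be the Banach algebra of bounded degree zero operators $a$ on $E$ such that $da-ad$ is approximable.
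\end{define}

\begin{prop}\label{index}
Let $\pi$ be a representation of $\Gamma$ by chain maps on a split resolution $E$, trivial on $\C$, with $\|\pi(g)\|\le\exp(s\ell(g))$. Let $h$ be a form over $\ell^1_{2s}(\Gamma;\B)$. If $[\pi^\sharp h]=0$ in $\Phi(D(E))$, then $[h]=0$ in $\Phi(\C)$.
\end{prop}

\begin{proof}
Put $Z^j=\ker d|_{E^j}$, so that $Z^0=\C$, and put $Z^{n+1}=0$. The contraction identifies $E^j$ with $Z^j\oplus Z^{j+1}$ and $d$ with $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. An element $a\in D(E)$ has components
\[a_j=\begin{pmatrix}\alpha_j&\beta_j\\ \kappa_j&\alpha_j'\end{pmatrix},\qquad\kappa_j\in\K,\quad\alpha_j'-\alpha_{j+1}\in\K.\]
For a chain map, $\kappa_j=0$ and $\alpha'_j=\alpha_{j+1}$. Let $\theta_t(a)$ be obtained by replacing each $\beta_j$ with $(1-t)\beta_j$. Then $\theta_t$ is multiplicative modulo $\K$, and it is multiplicative on chain maps.

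Let $\mathcal E$ be the Banach algebra of norm continuous paths $(b_t)_{t\in[0,1]}$ of degree zero operators on $E$ such that $b_0\in D(E)$ and $b_t-\theta_t(b_0)\in\K$ for all $t$. Evaluation at $0$ has the linear section $\theta$, and its kernel is a cone. By Lemma \ref{Phi}, $\Phi(\mathcal E)\to\Phi(D(E))$ is injective. The representation $\pi$ lifts to $\tilde\pi=\theta\circ\pi:\C[\Gamma]\to\mathcal E$, so $[\tilde\pi^\sharp h]=0$.

Put $Z'=\bigoplus_{j\ge1}Z^j$ and $Z=\C\oplus Z'$. Then $E^{\rm ev}=Z$ and $E^{\rm odd}=Z'$. As in Cuntz's picture of $KK$-theory, consider
\[M=\{(v,w)\in\mathcal L(Z)^2:v-w\in\K(Z)\}.\]
The formula $b\mapsto(b_1^{\rm ev},0\oplus b_1^{\rm odd})$ defines a homomorphism $\mathcal E\to M$. It sends $\tilde\pi(g)$ to $(1\oplus\pi'(g),0\oplus\pi'(g))$, where $\pi'$ is the restriction of $\pi$ to $Z'$. This representation factors through the vertical maps in the morphism of split extensions
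\[\begin{CD}
0@>>>\C@>>>\C\times\mathcal L(Z')@>>>\mathcal L(Z')@>>>0\\
@.@VVV@VVV@VVV\\
0@>>>\K(Z)@>>>M@>>>\mathcal L(Z)@>>>0.
\end{CD}\]
The middle map is $(z,w)\mapsto(z\oplus w,0\oplus w)$. The lower row is split by the diagonal, so the splittings are compatible.

The class of $(1,\pi')^\sharp h$ has component $[h]$ in $\Phi(\C)$, and its image in $\Phi(M)$ is zero. Hence $[h]$ maps to zero in $\Phi(\K(Z))$. But $\C\to\K(Z)$ is the corner of a rank one idempotent, so it induces an isomorphism by Lemma \ref{Phi}.
\end{proof}

\section{Differential forms on a space of measures}

In this section $\Gamma$ is arbitrary, $Y$ is a nonempty totally disconnected compact metrizable $\Gamma$-space, and $X=\Prob(Y)$. A locally constant complex function on $Y$ defines an affine function on $X$. Let $V$ be the space of these functions modulo constants. Its elements can be evaluated on $X-X=\{x-x':x,x'\in X\}$. All affine self-maps of $X$ used below preserve this class of functions.

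\subsection{A norm on exterior powers}
Call $(\varphi_1,\dots,\varphi_j)\in V^j$ \emph{admissible} if $\sum_i|\varphi_i(v)|^2\le1$ for all $v\in X-X$. For $\alpha\in\Lambda^jV$, let $\|\alpha\|$ be the infimum of $\sum_k|t_k|$ over all finite decompositions
\[\alpha=\sum_kt_k\,\varphi_{k,1}\wedge\cdots\wedge\varphi_{k,j}\]
with admissible tuples. On $\Lambda^0V=\C$ we use the absolute value.

\begin{lemma}\label{hadamard}
For $v\in X-X$, $\varphi\in V$ and $\alpha\in\Lambda^jV$,
\[\|\iota_v\alpha\|\le\|\alpha\|,\qquad\|\varphi\wedge\alpha\|\le2\sqrt{j+1}\,\|\varphi\|\,\|\alpha\|.\]
An affine self-map of $X$ whose linear part sends $X-X$ into $t(X-X)$ acts on $\Lambda^jV$ with norm at most $t^j$. In particular, $\Gamma$ acts isometrically.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is the wedge of an admissible tuple. A unitary change of the tuple preserves admissibility and multiplies $\alpha$ by a number of modulus one. So we may assume $\varphi_i(v)=0$ for $i\ge2$. Then $\iota_v\alpha=\varphi_1(v)\varphi_2\wedge\cdots\wedge\varphi_j$, which gives the first bound.

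If $\|\varphi\|\le1$, the tuple formed by $(j+1)^{-1/2}\varphi$ and the elements $(j/(j+1))^{1/2}\varphi_i$ is admissible. Since $(1+1/j)^{j/2}<2$, the second bound follows. The remaining claims are immediate from the definition.
\end{proof}

Iterating the first bound gives $|\alpha(v_1,\dots,v_j)|\le\|\alpha\|$ for $v_i\in X-X$, so $\|\cdot\|$ is a norm.

A finite clopen partition of $Y$ gives an affine map from $X$ onto a simplex. Let $\Omega^j$ be the space of pull-backs of smooth $j$-forms along such maps, with the norm $\|\omega\|=\sup_{x\in X}\|\omega(x)\|$. The algebra $\Omega^0$ is dense in $C(X)$.

For an affine map $r:X\to X$, put $r_t=(1-t)r+t\,\mathrm{id}$, let $\dot r_t$ be its linear part, and define
\[(H_r\omega)(x)=\int_0^1\dot r_t^*\,\iota_{x-r(x)}\,\omega(r_t(x))\,dt.\]
The homotopy formula and Lemma \ref{hadamard} give
\[dH_r+H_rd=1-r^*,\qquad\|H_r\|\le1.\]
Two special cases have better bounds. Fix $x_0\in X$, and let $H$ be the operator for the constant map $x_0$. Then $\|H\|\le1/j$ on $\Omega^j$. For $s_{\varepsilon,a}(x)=(1-\varepsilon)x+\varepsilon a$, we have $\|H_{s_{\varepsilon,a}}\|\le\varepsilon$.

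\subsection{A small parametrix}
Fix $n\ge2$, $s>0$ and a finite set $\mathcal F\subseteq\Omega^0$. Put
\[\delta=\frac1{n+1},\qquad c_f=df\wedge,\qquad L_f=2\sqrt{n+1}\,\|df\|,\qquad\beta_f=\delta L_f=\frac{2\|df\|}{\sqrt{n+1}}.\]

\begin{lemma}\label{renorm}
There are equivalent norms $\|\cdot\|'$ on $\Omega^0,\dots,\Omega^{n+1}$, an operator $R$ of degree $-1$ and a chain map $S$ such that $dR+Rd=1-S$ and the following hold.
\begin{enumerate}
\item $\|g\|'\le\exp(s\ell(g))$ for $g\in\Gamma$, and multiplication by $f\in\Omega^0$ has norm at most $\|f\|_\infty$.
\item $\|c_f\|'\le L_f$ in degrees at most $n$ for $f\in\mathcal F$, and $\|H\|'\le\delta$ on $\Omega^{n+1}$.
\item $\|R\|'\le2\delta$ and $\|S\|'\le1$.
\item $S$ is approximable from the norm $\|\omega\|$ to the norm $\|\omega\|+\|d\omega\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m$ with $\exp(-sm)\le\delta^{n+2}$. Choose a finite dimensional subspace $U\subseteq V$ such that $d(gf)$ takes values in $U$ whenever $f\in\mathcal F$ and $\ell(g)\le m$. Choose a clopen partition of $Y$ on whose pieces all elements of $gU$, for $\ell(g)\le m$, are constant. Collapse each piece to one of its points. This gives an affine retraction $r$ of $X$ onto a finite dimensional simplex $\Delta$, and $\varphi\circ grg^{-1}=\varphi$ for every function $\varphi$ representing an element of $U$ and $\ell(g)\le m$.

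Consider the following operators on $\bigoplus_{j\le n+1}\Omega^j$, extended by zero in the degrees not mentioned:
\begin{enumerate}
\item[(a)] $\exp(-s\ell(g))\,g$ for $g\in\Gamma$;
\item[(b)] multiplication by $f\in\Omega^0$ with $\|f\|_\infty\le1$;
\item[(c)] $c_f/L_f$ in degrees at most $n$, for nonconstant $f\in\mathcal F$;
\item[(d)] $H/\delta$ on $\Omega^{n+1}$;
\item[(e)] $(s_{\varepsilon,a}\circ r)^*$ for all $\varepsilon\in[0,1]$ and $a\in\Delta$;
\item[(f)] $H_r/\delta$.
\end{enumerate}
Those of types (a)--(e) are contractions, and (f) has norm at most $1/\delta$. We claim that all words in these operators are uniformly bounded.

Let $\Omega_q$ be the span of the forms $\varphi_1\wedge\cdots\wedge\varphi_k\wedge\eta$ with $k\ge0$, $\varphi_i\in U$ and $\deg\eta\le q$. Then $\Omega_{-1}=0$, and $\Omega_{n+1}$ contains all forms under consideration. Let $\ell(g)\le m$. The conjugates by $g$ of the operators (b)--(e) preserve $\Omega_q$. For (d) and (e), this is because the affine maps involved act on $U$ by scalars and contraction is a derivation. The conjugate $gH_rg^{-1}=H_{grg^{-1}}$ maps $\Omega_q$ into $\Omega_{q-1}$, because the corresponding homotopy fixes $U$ and $U$ annihilates $x-grg^{-1}x$.

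Suppose that a word has $n+2$ letters of type (f) and that its group letters have total length at most $m$. Moving the group letters to the right conjugates the other letters by elements of length at most $m$, so the word is zero. Hence any word with exactly $n+2$ letters (f) has norm at most $\delta^{-n-2}\exp(-sm)\le1$. Cutting an arbitrary word into such blocks and a remainder bounds its norm by $\delta^{-n-1}$. This proves the claim.

Define $\|\omega\|'=\sup_w\|w\omega\|$, where $w$ runs over all words including the empty one. This is an equivalent norm in which (a)--(f) are contractions, so (1) and (2) hold.

Let $\nu$ be a smooth probability density supported in the interior of $\Delta$, and put
\[S=\int(s_{\varepsilon,a}\circ r)^*\,d\nu(a),\qquad R=H_r+r^*\int H_{s_{\varepsilon,a}}\,d\nu(a).\]
Then $dR+Rd=1-S$ and $\|S\|'\le1$. The second term of $R$ has norm at most $\varepsilon$ in the original norm. Since $\|\cdot\|'$ does not depend on $\varepsilon$, we get $\|R\|'\le2\delta$ for small $\varepsilon>0$.

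Finally, $S$ restricts a form to $\Delta$, applies an integral operator with smooth kernel on $\Delta\times\Delta$, and pulls back by $r$. Approximating the kernel by polynomials in the $C^1$-norm proves (4).
\end{proof}

\subsection{The truncated complex}
For $j<n$, let $E^j=\hat E^j$ be the completion of $\Omega^j$ in the norm
\[|\eta|=\|\eta\|'+\delta\|d\eta\|'.\]
Let $\hat E^n$ be the completion of $\Omega^n$ in $|\omega|=\|\omega\|'$, and let $E^n\subseteq\hat E^n$ be the closure of the closed forms. The operator $H$ is bounded in these norms and contracts the augmented complex, so $E$ is a split resolution.

The group acts on $\hat E$, and by chain maps on $E$, through a representation $\pi$ with $\|\pi(g)\|\le\exp(s\ell(g))$. Multiplication gives a covariant representation $\mathbf m$ of $\Omega^0$ on $\hat E$, which need not preserve $E^n$.

\begin{prop}\label{almost}
For each $f\in\mathcal F$ there is $\psi(f)\in D(E)$ such that
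\[\|\mathbf m(f)\|\le\|f\|_\infty+\beta_f,\qquad\|\psi(f)-\mathbf m(f)|_E\|\le5\beta_f.\]
\end{prop}

\begin{proof}
Write $c=c_f$, $L=L_f$ and $\beta=\beta_f$. The first bound follows from $d(f\eta)=c\eta+f\,d\eta$. Define an operator $k$ of degree $-1$ by
\[k=R\ \text{ on }\Omega^j\ (j<n),\qquad k=RdH\ \text{ on }\Omega^n,\qquad k=H\ \text{ on }\Omega^{n+1}.\]
Using $dHd=d$, we find that $1-dk-kd$ equals $S$ on $\Omega^j$ for $j<n$, and equals $SdH=dSH$ on $\Omega^n$. Put
\[\psi(f)=\mathbf m(f)-kc.\]

If $\omega\in\Omega^n$ is closed, then so is $c\omega$, and $d\psi(f)\omega=c\omega-dHc\omega=0$. Moreover, $\|kc\omega\|'\le\delta L\|\omega\|'=\beta|\omega|$.

Now let $\eta\in\Omega^j$ with $j<n$. Since $dc=-cd$,
\begin{equation}\label{comm}
(d\psi(f)-\psi(f)d)\eta=(1-dk-kd)c\eta=\begin{cases}Sc\eta,&j<n-1,\\ dSHc\eta,&j=n-1.\end{cases}
\end{equation}
This is an approximable operator $E^j\to E^{j+1}$ by Lemma \ref{renorm}(4).

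It remains to estimate $|kc\eta|$. For $j=n-1$ we have $dHc\eta=c\eta+Hc\,d\eta$, and $\|Hc\|'\le\beta$ on $\Omega^n$. So for all $j<n$,
\[\|kc\eta\|'\le2\delta\big(L\|\eta\|'+\beta\|d\eta\|'\big)=2\beta|\eta|,\]
and the right side of \eqref{comm} has $\|\cdot\|'$-norm at most $L\|\eta\|'+\beta\|d\eta\|'$. The bounds already obtained, applied to the closed form $d\eta$, give $\|kc\,d\eta\|'\le2\beta\|d\eta\|'$. From
\[dkc\eta=c\eta+kc\,d\eta-(d\psi(f)-\psi(f)d)\eta\]
we get
\[\delta\|dkc\eta\|'\le2\beta\|\eta\|'+3\beta\delta\|d\eta\|'\le3\beta|\eta|.\]
Thus $|kc\eta|\le5\beta|\eta|$.
\end{proof}

\section{Transfer and assembly}

\subsection{The transfer theorem}

\begin{theorem}\label{transfer}
Let $\Gamma$ be any countable group, $\B$ a coefficient algebra, and $X=\Prob(Y)$ as above. In both the linear and the hermitian case, the unit $\C\to C(X)$ induces an injection $\Phi(\C)\to\Phi(C(X))$.
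\end{theorem}

\begin{proof}
Choose a countable dense $\Gamma$-invariant unital $\Q[i]$-subalgebra $\mathcal O\subseteq\Omega^0$, and exhaust it by increasing finite sets $\mathcal F_n$. Apply the previous section with $n$, $s=1/n$ and $\mathcal F_n$. This gives $E_n$, $\pi_n$ and $\psi_n$. Put $D_n=D(E_n)$ and $D_\infty=\prod D_n/\bigoplus D_n$, with the limit superior norm.

For fixed $f\in\mathcal O$, we have $\beta_f=2\|df\|/\sqrt{n+1}\to0$. Since $\mathbf m$ is a covariant homomorphism, Proposition \ref{almost} shows that $f\mapsto(\psi_n(f))_n$ is a contractive unital homomorphism $\mathcal O\to D_\infty$. It extends to $\psi:C(X)\to D_\infty$. It is covariant for $\pi=(\pi_n)_n$, and $\|\pi(g)\|\le1$ in $D_\infty$.

Put $\mathcal R_n=\ell^1(\Gamma;\B\pt\N(D_n))$. The formula $(b\otimes\xi)g\mapsto(b\otimes\N(\psi)(\xi)u_\pi(g))g$, followed by a choice of representing sequences, defines a contractive $*$-homomorphism
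\[\Theta:\ell^1\big(\Gamma;\B\pt\N(C(X))\big)\to\prod\mathcal R_n\big/\bigoplus\mathcal R_n.\]

Let $x\in\Phi(\C)$ map to zero in $\Phi(C(X))$. In the hermitian case, replace $x$ by a nonzero multiple. We may then assume that $x$ is the class of a form $h$ whose image vanishes in $W$, respectively in $K_1$. We may take $h$ finitely supported. Approximating $h^{-1}$ by a finitely supported matrix shows that $h$ is invertible over $\ell^1_{2/n}(\Gamma;\B)$ for large $n$.

The image of $h$ under $\Theta$ is represented by the sequence $(\pi_n^\sharp h)_n$. After stabilization it equals $v^*Jv$, where $J$ is a scalar form and $v$ is a finite product of exponentials. Lifting the exponents gives products of exponentials $v_n$ over $\mathcal R_n^+$, bounded together with their inverses, such that
\[\|\pi_n^\sharp h-v_n^*Jv_n\|\to0.\]
In the linear case the same holds with $v$ and $v_n$ in place of $v^*Jv$ and $v_n^*Jv_n$. Therefore $[\pi_n^\sharp h]=0$ in $\Phi(D_n)$ for large $n$, and $x=0$ by Proposition \ref{index}.
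\end{proof}

\subsection{The vanishing property}

\begin{define}
A group $\Gamma$ has the \emph{vanishing property} if
\[K_1(\ell^1(\Gamma;B\pt\CC))=0=\WW(\ell^1(\Gamma;B\pt\CC))\]
for every weakly contractible $B$ and every coefficient algebra $\CC$.
\end{define}

Finite groups have this property by Corollary \ref{KK}.

\begin{prop}\label{perm}
Let $p:\Gamma\to Q$ be a homomorphism to a coarsely embeddable group. If $p^{-1}(G)$ has the vanishing property for every finite subgroup $G\subseteq Q$, then so does $\Gamma$.
\end{prop}

\begin{proof}
Take $\B=B\pt\CC$ with $B$ weakly contractible. We first show that $\Phi(p^*C)=0$ when $C$ is induced from a finite subgroup $G\subseteq Q$. Such a $C$ is a direct sum over $a\in Q/G$, with central projections $e_a$ in its multiplier algebra.

In the linear case put $\mathcal Z=Q/G$. In the hermitian case let $\mathcal Z$ consist of the subsets $z=\{a,b\}$ of $Q/G$ with one or two elements. Put $e_z=e_a\otimes e_a^\flat$ if $a=b$, and $e_z=e_a\otimes e_b^\flat+e_b\otimes e_a^\flat$ otherwise. In either case the $e_z$ are orthogonal central idempotent multipliers of $\N(C)$, self-adjoint in the hermitian case, whose ranges span a dense subspace. The group $\Gamma$ permutes them. Each stabilizer $\Gamma_z$ is the preimage of a finite subgroup of $Q$.

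Let $\mathcal R=\ell^1(\Gamma;\B\pt\N(C))$. Let $z_1,z_2,\dots$ represent the $\Gamma$-orbits in $\mathcal Z$, put $e=e_{z_1}+\dots+e_{z_k}$, and let $\mathcal R_k$ be the closed span of $\mathcal Re\mathcal R$. These ideals have dense union, and
\[e\mathcal R_ke=\bigoplus_{i\le k}\ell^1\big(\Gamma_{z_i};B\pt\CC\pt e_{z_i}\N(C)\big).\]
The functor $T$ vanishes on this algebra by hypothesis. Lemma \ref{morita} and continuity give $T(\mathcal R)=0$.

Suspensions of induced algebras are induced. By Corollary \ref{KK}, it follows that $\Phi(p^*C)=0$ for all $C\in\CI$. By (K3), this includes $C=C(\Prob(Y))$ for a suitable $Y$. Theorem \ref{transfer} now gives $\Phi(\C)=0$.
\end{proof}

\begin{cor}\label{ext}
Extensions of coarsely embeddable groups have the vanishing property.
\end{cor}

\begin{proof}
For a coarsely embeddable group, take $p=\mathrm{id}$. In general, take $p:\Gamma\to\Gamma/\Lambda$. Preimages of finite subgroups contain $\Lambda$ with finite index, so they are coarsely embeddable.
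\end{proof}

\begin{theorem}\label{bost}
If $\Gamma$ has the vanishing property, then both conclusions of Theorem \ref{B} hold for $\Gamma$.
\end{theorem}

\begin{proof}
The Bost map is a natural transformation between homological functors that preserve direct sums. It is an isomorphism on proper algebras \cite[\S1.7]{La}, and hence on $\CI$. Both functors vanish on weakly contractible algebras; for $K_0$, take a suspension. The triangle $P\otimes B\to B\to P'\otimes B$ gives (1).

Since $\WW(\ell^1(\Gamma;P'))=0$, the map $\WW(\ell^1(\Gamma;P))\to\WW(\ell^1(\Gamma))$ is surjective. The signature $\WW(\ell^1(\Gamma;B))\to K_0(B\rtimes\Gamma)\otimes\Q$ is natural on $KK^\Gamma$. By (K2), the signature of every form over $\ell^1(\Gamma)$ therefore lies in the image of $\mu_\Gamma\otimes\Q$. Given $h$ as in (2), apply this to the form $(h\oplus h,\,1_k\oplus-1_k)$ over $\ell^1(\Gamma)^+=\ell^1(\Gamma)\times\C$. Its signature is $2\sigma(h)$.
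\end{proof}

\section{The relative Novikov property}

\subsection{General results}

\begin{theorem}\label{general}
Let $\phi:\Gamma_1\to\Gamma_2$ be a homomorphism. Assume that $\Gamma_1$ has the vanishing property and that $\mu_{\Gamma_1}$ and $\mu_{\Gamma_2}$ are rationally injective. Then the relative Novikov conjecture holds for $\phi$, and $\phi$ has the $\ell^1$-strong relative Novikov property.
\end{theorem}

\begin{proof}
All abelian groups in this proof are tensored with $\Q$. We first show that, for $y\in K_*(B\Gamma_2)$,
\begin{equation}\label{key}
\mu_{\Gamma_2}\iota(y)\in\phi_*(\operatorname{im}\mu_{\Gamma_1})\quad\Longrightarrow\quad y\in\operatorname{im}(B\phi)_*.
\end{equation}
If $\mu_{\Gamma_2}\iota(y)=\phi_*\mu_{\Gamma_1}(a)$, then naturality and injectivity give $\iota(y)=\phi_*a$. Applying $\varrho$ gives $y=(B\phi)_*\varrho(a)$.

Let $z\in K_*(B\phi)$ lie in the kernel of the $\ell^1$-relative assembly map. Its boundary vanishes, because $\mu_{\Gamma_1}\iota$ is injective. So $z$ comes from some $y\in K_*(B\Gamma_2)$. By \eqref{ladder}, $y$ assembles to $\phi_*x$ for some $x\in K_*(\ell^1(\Gamma_1))$. By Theorem \ref{bost}, the image of $x$ in $K_*(C^*\Gamma_1)$ lies in $\operatorname{im}\mu_{\Gamma_1}$. Now \eqref{key} gives $z=0$.

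For the relative Novikov conjecture we may multiply the manifolds by a torus and replace $\phi$ with $\phi\times\mathrm{id}_{\Z^k}$. Injectivity of assembly is preserved, by the K\"unneth formula. So is the vanishing property, by Proposition \ref{perm} for the projection to $\Z^k$. We may thus assume that the manifolds have dimension $n\equiv0\bmod4$.

By (L1), it suffices to show that $A(z)=0$ implies $z=0$ for $z\in H_n(B\phi;\LL^\bullet)$. The boundary of $z$ vanishes, since $A$ is injective for $\Gamma_1$ by (L2). So $z$ comes from some $y\in H_n(B\Gamma_2;\LL^\bullet)$, and $A(y)=\phi_*x$ for some $x\in L^n(\Z\Gamma_1)$. Then
\[\mu_{\Gamma_2}\iota(y')=\sigma A(y)=\phi_*\sigma(x).\]
An invertible matrix over $\C[\Gamma_1]$ is invertible over $\ell^1(\Gamma_1)$, so $\sigma(x)\in\operatorname{im}\mu_{\Gamma_1}$ by Theorem \ref{bost}. By \eqref{key}, $y'$ comes from $B\Gamma_1$. Hence so does every homogeneous component of $y$, and $z=0$.
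\end{proof}

\subsection{Coarsely embeddable groups}

\begin{cor}\label{maincor}
The conclusions of Theorem \ref{general} hold if $\Gamma_1$ is an extension of coarsely embeddable groups and $\mu_{\Gamma_2}$ is rationally injective. In particular, they hold if $\ker\phi$ and $\Gamma_2$ are coarsely embeddable.
\end{cor}

\begin{proof}
The Baum--Connes assembly map is injective for coarsely embeddable groups \cite{STY} and for extensions of coarsely embeddable groups \cite{De}. The vanishing property holds by Corollary \ref{ext}.
\end{proof}

\subsection{Hyperbolic groups}
Kazhdan projections are a classical obstruction to surjectivity of $\mu_\Gamma$. It is noted in \cite{TXY} that they therefore block the five lemma. In fact they obstruct injectivity of relative assembly.

\begin{theorem}\label{counter}
Let $\phi:\Gamma_1\to\Gamma_2$ be surjective, with kernel having property (T). Let $\A_1,\A_2$ be $C^*$-completions to which $\phi$ extends. Then $\mu^\phi$ vanishes on the image of $K_*(B\Gamma_2)$ in $K_*(B\phi)$. There are examples with $\Gamma_1$ and $\Gamma_2$ torsion-free hyperbolic in which this image contains an element of infinite order.
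\end{theorem}

\begin{proof}
Let $e\in C^*(\ker\phi)\subseteq C^*\Gamma_1$ be the Kazhdan projection. It is central, because $\ker\phi$ is normal. It satisfies $\phi(e)=1$ and $eg=e$ for $g\in\ker\phi$. Hence $\phi(g)\mapsto eg$ defines a $*$-homomorphism $C^*\Gamma_2\to C^*\Gamma_1$ that is a section of $\phi$.

The quotient map $C^*\Gamma_2\to\A_2$ therefore factors through $\A_1\to\A_2$. So every class assembled from $K_*(B\Gamma_2)$ comes from $K_*(\A_1)$. The first claim follows from \eqref{ladder}.

Let $\Gamma_2$ be the fundamental group of a closed oriented hyperbolic $3$-manifold. By Ollivier and Wise \cite[Theorem 1.1 and \S2.1]{OW}, there is a surjection $\Gamma_1\to\Gamma_2$ whose kernel has property (T), where $\Gamma_1$ is torsion-free, hyperbolic and of dimension $2$. Choose $y\in K_1(B\Gamma_2)$ whose Chern character has a nonzero component in $H_3(\Gamma_2;\Q)$. Since $H_3(\Gamma_1;\Q)=0$, no nonzero multiple of $y$ comes from $K_1(B\Gamma_1)$. Thus $y$ has an image of infinite order in $K_1(B\phi)$.
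\end{proof}

The proof uses only the diagram \eqref{ladder}, so for these torsion-free groups it applies equally to the assembly map of \cite{DTXY}. By Corollary \ref{maincor}, the same homomorphism satisfies the relative Novikov conjecture and has the $\ell^1$-strong relative Novikov property.

\end{document}
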